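\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf Optimal Sobolev regularity of $\bar\partial$ on nonsmooth pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the $\db$ equation in $W^{k,p}$ with no loss of regularity, for all $k\ge 0$, all $1<p\le 2$ and forms of every degree. The domain may be any bounded pseudoconvex domain whose boundary is Lipschitz apart from finitely many vertices modelled on that of the Hartogs triangle. The bound $p\le2$ is optimal for each $k$, already for smooth boundaries. The conclusion can also fail when the vertices are not isolated.
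\end{abstract}

\section{Introduction}

On the Hartogs triangle
$$\mathbb H=\{(z_1,z_2)\in\C^2: |z_1|<|z_2|<1\},$$
a $\db$-closed form that is smooth on the closure need not have a smooth primitive there \cite{CC}. Finite regularity, however, can be preserved. This was shown in H\"older spaces by Chaumat--Chollet \cite{CC} and Ma--Michel \cite{MM}, in $L^p$ by Zhang \cite{Z}, and in $W^{k,p}$ for $k\ge1$, $p>4$ by Pan and Zhang \cite{PZ}. Weighted estimates were obtained earlier in \cite{CS}. These proofs use the explicit shape of $\mathbb H$. The Sobolev estimates known on products \cite{YZ} and on convex domains of finite type \cite{Y} also rely on special geometry.

It is natural to ask which $W^{k,p}$ estimates follow from pseudoconvexity alone. For $p=2$, the classical results are those of H\"ormander \cite{Ho} for $k=0$ and of Kohn \cite{K} for all $k$ on smoothly bounded domains. Harrington \cite{Ha} allowed boundaries of finite smoothness, with a Sobolev order limited by that smoothness. Michel and Shaw \cite{MS} treated piecewise smooth boundaries with a loss of derivatives. For $p<2$ and $k=0$, there are the weighted estimates in one variable of Forn\ae ss--Sibony \cite{FS1} and Berndtsson \cite{B}, and the integral operators of Bonneau--Diederich \cite{BD}. For $p>2$, $L^p$ estimates can fail on smooth pseudoconvex domains \cite{FS2}.

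We answer the question for every $k$ and every $1<p<\infty$, on a class that contains both $\mathbb H$ and all bounded Lipschitz pseudoconvex domains.

\begin{definition}\label{vertex}
A boundary point of $\Omega\subset\C^n$, $n\ge2$, is a {\em Hartogs vertex} if, in some holomorphic coordinates centered at that point, $\Omega$ agrees near $0$ with the cone
$$\Gamma=\{(z',z_n): z_n\ne0,\ z'/z_n\in D\}$$
over a bounded Lipschitz domain $D\subset\C^{n-1}$.
\end{definition}

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain whose boundary is Lipschitz outside a finite, possibly empty, set of Hartogs vertices. Let $k\ge0$ be an integer, $1<p\le2$ and $1\le q\le n$. Then for every $\db$-closed $(0,q)$ form $f\in W^{k,p}(\Omega)$ there is a $(0,q-1)$ form $u$ with
$$\db u=f,\qquad \|u\|_{W^{k,p}(\Omega)}\le C\|f\|_{W^{k,p}(\Omega)},$$
where $C$ depends only on $\Omega$, $k$ and $p$.
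\end{theorem}

For $k\ge1$ and $p<2$ this appears to be new even when the boundary is $C^\infty$. Example \ref{ex1} gives one smooth pseudoconvex domain on which the conclusion fails for all $k\ge0$ and all $2<p<\infty$. Example \ref{ex2} shows that it can fail when singularities like that of $\mathbb H$ occur along a complex surface. On $\mathbb H$ itself our argument covers all $1<p<\infty$ (Remark \ref{H}), including the range $p\le4$ left open in \cite{PZ}. We do not treat $p=1$, and for $p<2$ we do not claim that $u$ depends linearly on $f$.

The proof has three steps. The first is a weighted $L^p$ estimate whose constant tends to zero as the curvature of the weight grows.

\begin{theorem}\label{Lp}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex open set, $1<p\le2$ and $q\ge1$. Suppose that $\phi\in C^\infty(\Omega)$ satisfies $\sum\phi_{j\bar l}\,\xi_j\bar\xi_l\ge t|\xi|^2$ for some $t>0$. Then for every $\db$-closed $(0,q)$ form $f\in L^p(\Omega,e^{-\phi})$, the equation $\db u=f$ has a solution with
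$$\|u\|_{L^p(\Omega,e^{-\phi})}\le C_p\,t^{-1/2}\|f\|_{L^p(\Omega,e^{-\phi})}.$$
\end{theorem}

To prove it, we apply H\"ormander's identity with a weight built from the form being estimated. This is analogous to second order estimates for the $p$-Laplacian, such as those of Cianchi and Maz'ya \cite{CM}.

In the second step we solve $\db$ for each derivative of $f$ and combine the solutions by Sobolev's integral representation. The factor $t^{-1/2}$ absorbs the errors made in patching, which is the role large weights play in \cite{K}. The argument works on manifolds.

\begin{theorem}\label{Lip}
Let $L$ be a holomorphic line bundle on a complex manifold $X$. Let $\Omega\Subset X$ be a locally pseudoconvex Lipschitz domain, and assume that a smooth strictly plurisubharmonic function exists near $\overline\Omega$. Then the conclusion of Theorem \ref{main} holds for $L$-valued forms on $\Omega$.
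\end{theorem}

In the third step we solve the equation near each vertex after subtracting a polynomial from the data, an idea taken from \cite{MM,PZ}. What remains is handled by Theorem \ref{Lip} on a blow-up of $\C^n$.

Section 2 fixes notation. Sections 3, 4 and 5 carry out the three steps, and the two examples close Sections 4 and 5.

\section{Notations and preliminaries}

\subsection{Forms and Sobolev spaces}

The space $W^{k,p}(\Omega)$ consists of the forms whose coefficients have weak derivatives $D^\alpha$, $|\alpha|\le k$, in $L^p(\Omega)$. The norm of $L^p(\Omega,e^{-\phi})$ is $(\int_\Omega|f|^pe^{-\phi})^{1/p}$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the data and of the running parameters.

The forms $d\bar z^J$ are declared orthonormal, and $\la\cdot,\cdot\ra$ is linear in its first argument. Put $\partial_j=\partial/\partial z_j$ and $\db_j=\partial/\partial\bar z_j$. Let $e_j=d\bar z_j\wedge{}$, with adjoint $\iota_j$, so that $e_l\iota_j+\iota_je_l=\delta_{jl}$. Set
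$$\vartheta=-\sum_j\iota_j\partial_j,\qquad \vartheta_\psi Y=e^{\psi}\vartheta(e^{-\psi}Y),$$
$$|\bar\nabla Y|^2=\sum_j|\db_jY|^2,\qquad \Theta_\psi(Y)=\sum_{j,l}\psi_{j\bar l}\la\iota_jY,\iota_lY\ra .$$
For a smooth real function $\psi$ and a smooth compactly supported form $Y$, H\"ormander's identity \cite{Ho} states that
\begin{equation}\label{HI}
\int\big(|\db Y|^2+|\vartheta_\psi Y|^2\big)e^{-\psi}=\int\big(|\bar\nabla Y|^2+\Theta_\psi(Y)\big)e^{-\psi}.
\end{equation}
Since $\db\vartheta+\vartheta\db=-\Delta/4$, the Calder\'on--Zygmund theorem \cite{St} gives, for compactly supported $Y$,
\begin{equation}\label{CZ}
\|\nabla Y\|_{L^p}\lesssim\|\db Y\|_{L^p}+\|\vartheta Y\|_{L^p},\qquad 1<p<\infty.
\end{equation}

\subsection{An integral representation}

Given a Lipschitz function $\lambda$ on $\C^n$ and $t\ge1$, define
$$\|f\|_{k,t;U}=\sum_{|\alpha|\le k}t^{-|\alpha|}\|e^{-t\lambda}D^\alpha f\|_{L^p(U)} .$$
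For a ball $B$, let $\widehat B=\{sy:0\le s\le1,\ y\in B\}$. The next lemma is Sobolev's representation formula (see \cite{Ma}) at scale $1/t$.

\begin{lem}\label{rep}
Let $k\ge1$ and $1<p<\infty$. There are integrable functions $K_\alpha$, $|\alpha|\le k$, supported in a compact subset of $\widehat B$, such that the operators $\mathcal K^t_\alpha g(z)=\int K_\alpha(y)g(z+y/t)\,dV_y$ have the following properties.

i). If $U,U'$ are open, $U+\widehat B\subset U'$ and $f\in W^{k,p}(U')$, then $f=\sum_{|\alpha|\le k}t^{-|\alpha|}\mathcal K^t_\alpha D^\alpha f$ on $U$.

ii). $\|\mathcal K^t_\alpha g\|_{k,t;\C^n}\lesssim\|g\|_{0,t;\C^n}$, uniformly in $t\ge1$.
\end{lem}

\begin{proof}
Take $\theta\in C_c^\infty(B)$ with integral $1$, and put $\theta_\alpha(y)=\theta(y)(-y)^\alpha/\alpha!$ in real coordinates. Let
$$K_\alpha=\theta_\alpha\quad(|\alpha|<k),\qquad K_\alpha(y)=k\int_0^1s^{k-1-2n}\theta_\alpha(y/s)\,ds\quad(|\alpha|=k).$$
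For smooth $f$, expand $f(z)$ by Taylor's formula about $z+y/t$ and integrate against $\theta(y)$. This gives i), and the general case follows by mollification.

For ii), a dilation reduces us to $t=1$, since $t\lambda(\cdot/t)$ has the same Lipschitz constant as $\lambda$. If $|\alpha|=k$, then $\widehat K_\alpha(\xi)=k\int_0^1s^{k-1}\widehat\theta_\alpha(s\xi)\,ds$. Hence, for all $|\alpha|\le k$,
$$|D^\gamma\widehat K_\alpha(\xi)|\lesssim(1+|\xi|)^{-k-|\gamma|}.$$
By the Mikhlin multiplier theorem \cite{St}, $\mathcal K^1_\alpha$ maps $L^p$ to $W^{k,p}$. To insert the weight, split $g$ over unit cubes. The kernel has compact support, and $e^{-\lambda}$ varies by a bounded factor on sets of bounded diameter.
\end{proof}

\section{Weighted $L^p$ estimates on pseudoconvex domains}

Throughout this section $1<p\le2$, $a=1-p/2\in[0,\frac12)$ and $\epsilon>0$. To a $(0,q)$ form $\beta$ we attach
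$$\rho=(\epsilon^2+|\beta|^2)^{1/2},\qquad Z=\rho^{-a}\beta,\qquad A=\rho^{-2a}\beta .$$
As functions of the vector $\beta$, the maps $Z$ and $A$ are smooth, $Z$ is a diffeomorphism, and their real differentials satisfy
\begin{equation}\label{diff}
\begin{gathered}
\tfrac p2\rho^{-a}|\xi|\le|dZ(\xi)|\le\rho^{-a}|\xi|,\qquad |dA(\xi)|\le\rho^{-2a}|\xi|,\\
\re\la dA(\xi),\xi\ra\ge(p-1)\rho^{-2a}|\xi|^2 .
\end{gathered}
\end{equation}
If $Z\in W^{1,2}_{loc}$, then $\rho^a\in L^2_{loc}$. So $\beta$ and $A$ belong to $W^{1,1}_{loc}$, with derivatives given by the chain rule.

\begin{pro}\label{basic}
Let $\phi$ be smooth on $\Omega$ and $Z\in W^{1,2}_{loc}(\Omega)$. Let $\chi\ge0$ be Lipschitz with compact support in $\Omega$. Then, with $C_0$ depending only on $p$,
\begin{equation}\label{be}
\int\chi^2\Theta_\phi(Z)e^{-\phi}\le C_0\int\Big(\chi^2|\rho^{-a}\db\beta|^2+\chi^2|\rho^{a}\vartheta_\phi A|^2+|\nabla\chi|^2|Z|^2\Big)e^{-\phi}.
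\end{equation}
\end{pro}

\begin{proof}
By \eqref{diff}, both $\rho^{-a}\db\beta$ and $\rho^a\vartheta_\phi A$ have the form $M(Z)\nabla Z+M'(z)Z$, with $M$ bounded and continuous and $M'$ smooth. When $Z$ is mollified, these expressions converge in $L^2_{loc}$ along a subsequence. We may therefore assume that $\beta$ and $\chi$ are smooth.

Apply \eqref{HI} with $Y=\chi\beta$ and $\psi=\phi+a\log\rho^2$. To compute $\Theta_\psi$, set
$$\tau_j=\rho^{-2}\la\partial_j\beta,\beta\ra,\qquad\sigma_j=\rho^{-2}\la\db_j\beta,\beta\ra,\qquad\sigma=\sum\sigma_j\,d\bar z_j .$$
Then $\partial_j\log\rho^2=\tau_j+\bar\sigma_j$. The second derivatives of $\beta$ cancel in $\db_l\tau_j-\partial_j\sigma_l$, and we get
\begin{equation}\label{hess}
(\log\rho^2)_{j\bar l}=\partial_j\sigma_l+\db_l\bar\sigma_j+P_{jl}-N_{jl},
\end{equation}
where
$$P_{jl}=\rho^{-2}\la\partial_j\beta,\partial_l\beta\ra-\tau_j\bar\tau_l,\qquad N_{jl}=\rho^{-2}\la\db_l\beta,\db_j\beta\ra-\sigma_l\bar\sigma_j .$$
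The matrices $P$ and $N$ are positive semidefinite by the Cauchy--Schwarz inequality. The matrix $(\la\iota_jY,\iota_lY\ra)$ lies between $0$ and $|Y|^2I$. Thus
\begin{equation}\label{PN}
\sum(P_{jl}-N_{jl})\la\iota_jY,\iota_lY\ra\ge-|Y|^2\operatorname{tr}N\ge-\chi^2\big(|\bar\nabla\beta|^2-\rho^2|\sigma|^2\big).
\end{equation}
We may multiply this by $a$ because $a\ge0$. This is where $p\le2$ is essential.

The first two terms of \eqref{hess} contribute $2a\re I$ to \eqref{HI}, where
$$I=\int\sum_{j,l}\partial_j\sigma_l\,\la\iota_jY,\iota_lY\ra e^{-\psi}.$$
Integrating by parts in $z_j$ and using $e_l\iota_j=\delta_{jl}-\iota_je_l$, we find
\begin{equation}\label{I}
I=\int\Big(\la\sigma\wedge\vartheta_\psi Y,Y\ra+\la\sigma\wedge Y,\db Y\ra-\sum_j\sigma_j\la Y,\db_jY\ra\Big)e^{-\psi}.
\end{equation}
Note that $\sum\sigma_j\la\beta,\db_j\beta\ra=\rho^2|\sigma|^2\le|\bar\nabla\beta|^2$. Hence the principal terms of $|\bar\nabla Y|^2$, \eqref{PN} and \eqref{I} add up to $\chi^2$ times
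$$|\bar\nabla\beta|^2-a\big(|\bar\nabla\beta|^2-\rho^2|\sigma|^2\big)-2a\rho^2|\sigma|^2\ge(1-2a)|\bar\nabla\beta|^2=(p-1)|\bar\nabla\beta|^2 .$$
Put $R=|\db Y|+|\vartheta_\psi Y|+|\nabla\chi||\beta|$. The remaining terms are bounded below by $-C\chi|\bar\nabla\beta|R$, with $C$ absolute. Therefore
$$\int R^2e^{-\psi}\ge\int\Big(\Theta_\phi(Y)+(p-1)\chi^2|\bar\nabla\beta|^2-C\chi|\bar\nabla\beta|R\Big)e^{-\psi}.$$
Since $p>1$, it follows that $\int\Theta_\phi(Y)e^{-\psi}\le C_p\int R^2e^{-\psi}$. This gives \eqref{be}, because $e^{-\psi}=\rho^{-2a}e^{-\phi}$ and $\vartheta_\psi\beta=\rho^{2a}\vartheta_\phi A$.
\end{proof}

We shall apply \eqref{be} to the minimizer of a convex functional. The next lemma supplies the regularity this requires.

\begin{lem}\label{reg}
Let $p'=p/(p-1)$. If $\beta\in L^p_{loc}$, $\db\beta=0$ and $\vartheta A\in L^{p'}_{loc}$, then $Z\in W^{1,2}_{loc}$.
\end{lem}

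\begin{proof}
Let $G$ be convolution with the fundamental solution of $-\Delta/4$, and let $\eta_0$ be a cutoff equal to $1$ on a given ball. On that ball $\beta=\db v+b$, where
$$v=\vartheta G(\eta_0\beta)\in W^{1,p}_{loc},\qquad \vartheta v=0,$$
and $b=\vartheta G(\db\eta_0\wedge\beta)$ is smooth. Take a cutoff $\eta$ supported in the ball and a difference quotient $\Delta_h$ with small step $h$. As $A\in L^{p'}_{loc}$, the number
$$E=\int\eta^2\re\la\Delta_hA,\Delta_h\beta\ra$$
is finite. For vectors $x,y$, integrating \eqref{diff} along the segment between them gives
$$\frac{\re\la A(x)-A(y),x-y\ra}{p-1}\ge\max\Big\{|Z(x)-Z(y)|^2,\ \frac{|x-y|^2}{(\rho(x)+\rho(y))^{2-p}}\Big\}.$$
Hence $\|\eta\Delta_hZ\|_{L^2}\lesssim E^{1/2}$ and, by H\"older's inequality, $\|\eta\Delta_h\beta\|_{L^p}\lesssim E^{1/2}$. In this proof the constants may depend on $\beta$, but not on $h$.

Let $\gamma=\eta\Delta_hv$. By \eqref{CZ}, $\|\gamma\|_{W^{1,p}}\lesssim1+E^{1/2}$. Moreover,
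$$\eta^2\Delta_h\beta=\db(\eta\gamma)-2\db\eta\wedge\gamma+\eta^2\Delta_hb .$$
Substitute this into $E$ and move the difference quotient off $A$. We obtain
$$E\le\Big|\int\la\vartheta A,\Delta_{-h}(\eta\gamma)\ra\Big|+\Big|\int\la A,\Delta_{-h}(\eta^2\Delta_hb-2\db\eta\wedge\gamma)\ra\Big|\lesssim1+E^{1/2}.$$
So $E$, and with it $\|\eta\Delta_hZ\|_{L^2}$, stays bounded as $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
Let $d$ be the distance to $b\Omega$. Assume first that
\begin{equation}\label{steep}
\phi\ge0\quad\text{and}\quad\sum\phi_{j\bar l}\,\xi_j\bar\xi_l\ge2C_0d^{-2}|\xi|^2\quad\text{outside a compact subset of }\Omega .
\end{equation}
Write $\|\cdot\|_r$ for the norm of $L^r(\Omega,e^{-\phi})$, and normalize $\|f\|_p=1$. For $\Lambda>0$ consider
$$J(u)=\int_\Omega\big(\epsilon^2+|f-\db u|^2\big)^{p/2}e^{-\phi}+\Lambda^p\|u\|_p^p$$
on the reflexive space of $(0,q-1)$ forms with $\|u\|_p+\|\db u\|_p<\infty$. Choose $\epsilon$ so small that $J(0)\le2$. The functional is convex, continuous and coercive, so it has a minimizer $u$.

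Put $\beta=f-\db u$. Then $\db\beta=0$, $\|\rho\|_p\le2$ and $\|u\|_p\le2/\Lambda$. The Euler--Lagrange equation is
$$\vartheta_\phi A=\Lambda^p|u|^{p-2}u,\qquad\text{so that}\qquad\|\vartheta_\phi A\|_{p'}\le2\Lambda .$$
By Lemma \ref{reg}, Proposition \ref{basic} applies to $\beta$.

Let $\chi=\min(1,d/r)$. Using \eqref{be} for $(\chi-s)_+$ and letting $s\downarrow0$, we see that it holds for $\chi$. Its last term is finite, since $|Z|^2\le\rho^p$. On $\{d<r\}$ we have $|\nabla\chi|\le\chi/d$, and elsewhere $\nabla\chi=0$ almost everywhere. So by \eqref{steep}, for small $r$ that term is at most half of the left side. Absorbing it and letting $r\to0$ gives
$$t\|Z\|_2^2\le2C_0\int_\Omega\rho^{2-p}|\vartheta_\phi A|^2e^{-\phi}\le2C_0\|\rho\|_p^{2-p}\|\vartheta_\phi A\|_{p'}^2\le16C_0\Lambda^2 .$$
By H\"older's inequality, $\|\beta\|_p^2\le\|\rho\|_p^{2-p}\|Z\|_2^2\le32C_0\Lambda^2/t$. Take $\Lambda^2=t/(128C_0)$. We have shown that every closed $f$ can be written as
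$$f=\db u+\beta,\qquad\|u\|_p\le C_pt^{-1/2}\|f\|_p,\qquad\|\beta\|_p\le\tfrac12\|f\|_p .$$
The form $\beta$ is again closed. Repeating the decomposition and summing proves the theorem under \eqref{steep}.

In general, let $\kappa$ be a smooth strictly plurisubharmonic exhaustion of $\Omega$. For each $c$ choose a smooth convex nondecreasing function $h_c$ that vanishes on $(-\infty,c]$ and grows so fast that $\phi+h_c(\kappa)$ satisfies \eqref{steep}. This weight is at least $\phi$, and it equals $\phi$ on $\{\kappa<c\}$. The corresponding solutions $u_c$ therefore satisfy the required bound on $\{\kappa<c\}$. A weak limit of $u_c$ in $L^p_{loc}$, as $c\to\infty$, is the desired solution.
\end{proof}

\section{Sobolev estimates on Lipschitz domains}

\begin{proof}[Proof of Theorem \ref{Lip}]
Let $\lambda$ be smooth and strictly plurisubharmonic near $\overline\Omega$. Each point of $\overline\Omega$ has coordinate balls $V\Subset V'$ such that $L$ is trivial near $\overline{V'}$ and $U'=\Omega\cap V'$ is pseudoconvex. Since $\Omega$ is locally the region above a Lipschitz graph, we may also arrange that $U=\Omega\cap V$ satisfies $U+\widehat B\subset U'$ for some small ball $B$. In this chart, extend $\lambda$ from $\overline{V'}$ to a Lipschitz function on $\C^n$.

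We claim that for $t\ge1$ there is a form $u_V$ on $U$ with
\begin{equation}\label{loc}
\db u_V=f,\qquad\|u_V\|_{k,t;U}\lesssim t^{-1/2}\|f\|_{k,t;U'} .
\end{equation}
Each $D^\alpha f$ with $|\alpha|\le k$ is $\db$-closed on $U'$. Theorem \ref{Lp}, with $\phi=pt\lambda$, gives forms $v_\alpha$ such that
$$\db v_\alpha=D^\alpha f,\qquad\|v_\alpha\|_{0,t;U'}\lesssim t^{-1/2}\|D^\alpha f\|_{0,t;U'} .$$
For $k=0$ this is the claim. For $k\ge1$, extend $v_\alpha$ by zero and set
$$u_V=\sum_{|\alpha|\le k}t^{-|\alpha|}\mathcal K^t_\alpha v_\alpha .$$
The operators $\mathcal K^t_\alpha$ commute with $\db$. On a compact subset of $U$, they use only values from a compact subset of $U'$. Hence the two parts of Lemma \ref{rep} give the two parts of \eqref{loc}.

Cover $\overline\Omega$ by finitely many such balls $V_j$. Take $\chi_j\in C_c^\infty(V_j)$ with $\sum\chi_j=1$ near $\overline\Omega$, and put $\|f\|_{(t)}=\sum_j\|f\|_{k,t;U_j'}$. Changes of coordinates, changes of trivialization and multiplication by fixed smooth functions are bounded in these norms uniformly in $t\ge1$. Thus $u=\sum\chi_ju_{V_j}$ satisfies
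$$f-\db u=-\sum\db\chi_j\wedge u_{V_j},\qquad\|u\|_{(t)}+\|f-\db u\|_{(t)}\le Ct^{-1/2}\|f\|_{(t)},$$
with $C$ independent of $t$. Fix $t$ with $Ct^{-1/2}\le\frac12$. The remainder $f-\db u$ is closed, so iteration produces an exact solution of norm at most $\|f\|_{(t)}$. For fixed $t$, this norm is equivalent to that of $W^{k,p}(\Omega)$.
\end{proof}

The bound $p\le2$ is needed at every Sobolev level. The following example adapts to $W^{k,p}$ the method of Forn\ae ss and Sibony \cite{FS1,FS2}, in which a weight forces solutions to be small at many points.

\begin{example}\label{ex1}
There is a bounded pseudoconvex domain $\Omega\subset\C^2$ with $C^\infty$ boundary such that, for every $k\ge0$ and $2<p<\infty$, some $\db$-closed $(0,1)$ form in $W^{k,p}(\Omega)$ has no primitive in $W^{k,p}(\Omega)$.
\end{example}

\begin{proof}
We begin in one variable. Fix a radial function $g\in C_c^\infty(\{|\zeta|<\frac18\})$ with integral $1$. For an integer $N\ge4$, let $\alpha=1-N^{-1/2}$ and $Q(\zeta)=\zeta^N-4^{-N}$, with roots $a_i$. Let $\Phi_N$ be the convolution of $\alpha\log|Q|$ with a nonnegative radial mollifier of radius $\eta<\frac18$. It is smooth and subharmonic. It equals $\alpha\log|Q|$ off the discs $|\zeta-a_i|<\eta$, and $e^{\Phi_N}\le C_N\eta^\alpha$ on those discs.

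Suppose that $v_{\bar\zeta}=g$ on the unit disc $\triangle$. Take $\chi\in C_c^\infty(\triangle)$ equal to $1$ on $|\zeta|\le\frac12$. The mean value property and integration by parts give
$$\frac1{Q(0)}=\int\frac{g\chi}{Q}=-\int\frac{v\chi_{\bar\zeta}}{Q}-\pi\sum_i\frac{v(a_i)}{Q'(a_i)} .$$
We have $|Q|\ge2^{-N-1}$ where $\chi_{\bar\zeta}\ne0$, and $v$ is holomorphic on $|\zeta-a_i|<\eta$. Hence
$$4^N\le\big(C2^{N(1-\alpha)}+C_N'\eta^{\alpha-2/p}\big)\|ve^{-\Phi_N}\|_{L^p(\triangle)},$$
with $C_N'$ independent of $p$ and $\eta$. Fix $\eta=\eta_N$ so that $C_N'\eta^{1/N}\le1$. For each $p>2$ and all large $N$ we have $\alpha-2/p\ge1/N$, and so
\begin{equation}\label{one}
\|ve^{-\Phi_N}\|_{L^p(\triangle)}\gtrsim2^{\sqrt N}4^{N\alpha},\qquad\text{while}\qquad e^{-\Phi_N}\le2\cdot4^{N\alpha}\ \text{ on }\operatorname{supp}g .
\end{equation}

Now let $\varphi_N(z)=\Phi_N(N^3(z-1/N))$. The discs $D_N=\{|z-1/N|<N^{-3}\}$ are disjoint, and $\varphi_N$ is harmonic outside a compact subset of $D_N$. Choose integers $m_N\ge N$ with $\|\varphi_N\|_{C^N(\{|z|\le N\})}\le2^{-N}m_N$. Then $\varphi=\sum\varphi_N/m_N$ is smooth and subharmonic on $\C$. Let $h$ be smooth and convex, zero on $(-\infty,1]$ and positive on $(1,\infty)$. Set
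$$\Omega=\{(z,w):|w|^2e^{2\varphi(z)}+h(|z|^2)<1\}.$$
This domain is bounded. Its defining function is plurisubharmonic and has no critical point on the boundary.

On $D_N$ write $\varphi-\varphi_N/m_N=\re H_N$, with $H_N$ holomorphic and bounded in every $C^l$ norm uniformly in $N$. Over $D_N$ use the coordinates $\zeta=N^3(z-1/N)$ and $W=we^{H_N}$, and write $m=m_N$. There $\Omega$ is given by
$$|\zeta|<1,\qquad |W|<e^{-\Phi_N(\zeta)/m},$$
where $|\Phi_N|/m\le1$. This change of coordinates distorts $W^{k,p}$ norms by at most a factor $N^C$, with $C=C(k,p)$.

The form $f_N=W^mg(\zeta)\,d\bar\zeta$, extended by zero, is smooth and closed. By \eqref{one},
$$\|f_N\|_{W^{k,p}(\Omega)}\lesssim N^Cm^{k-1/p}4^{N\alpha}.$$
Any primitive $u$ of $f_N$ is holomorphic in $W$, and its Taylor coefficient $v(\zeta)$ of order $m$ satisfies $v_{\bar\zeta}=g$. Estimating this coefficient on the circles $|W|=r$ and integrating, we get for large $N$
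$$\|u\|_{W^{k,p}(\Omega)}\gtrsim N^{-C}\|\partial_W^ku\|_{L^p}\gtrsim N^{-C}m^{k-1/p}\|ve^{-\Phi_N}\|_{L^p(\triangle)} .$$
So $\|u\|_{W^{k,p}}\gtrsim N^{-2C}2^{\sqrt N}\|f_N\|_{W^{k,p}}$, and no uniform estimate holds. By the open mapping theorem, some closed form in $W^{k,p}(\Omega)$ has no primitive in that space.
\end{proof}

\section{Optimal Sobolev regularity on domains with Hartogs vertices}

We first work on the cone $\Gamma$ of Definition \ref{vertex}. Its base $D$ is pseudoconvex, being a slice of $\Omega$ near the vertex. Put
$$\Gamma_r=\Gamma\cap\{|z_n|<r\},\qquad \delta_j(z)=2^{-j}z,\qquad S_j=\Gamma\cap\{2^{-j-1}<|z_n|<2^{1-j}\}.$$
Thus $S_j=\delta_j(S_0)$, and $S_0$ is a connected Lipschitz domain. For a form $f$ let
$$[f]_j=\|\delta_j^*f\|_{W^{k,p}(S_0)} .$$
Set $\kappa=k-2n/p$. Fix a non-integer $\gamma\in(\kappa-1,\kappa)$, and let $\nu=\gamma+q$. For a $(0,q-1)$ form $u$, scaling gives $\|u\|_{W^{k,p}(S_j)}\lesssim2^{j(\kappa+q-1)}[u]_j$. Since $\nu>\kappa+q-1$, it follows that
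\begin{equation}\label{back}
\|u\|_{W^{k,p}(\Gamma_{1/2})}\lesssim\sup_{j\ge2}2^{j\nu}[u]_j .
\end{equation}
Because $u$ has lower degree than $f$, we are free to take $\gamma<\kappa$. This avoids the exponents at which Hardy's inequality fails.

\subsection{Truncating the data at a vertex}

The following lemma is of a type familiar from the theory of conical points \cite{Ko}.

\begin{lem}\label{trunc}
Let $f\in W^{k,p}(\Gamma_2)$ be a $\db$-closed $(0,q)$ form of norm $1$. There is a $\db$-closed form $P$, with polynomial coefficients of degree less than $\gamma$ and of bounded size, such that $[f-P]_j\lesssim2^{-j\nu}$ for all $j\ge0$.
\end{lem}

\begin{proof}
If $k=0$, take $P=0$. Otherwise let $g$ be a coefficient of $f$. The Poincar\'e inequality on $S_0$ gives polynomials $P_j$ in $z,\bar z$, of degree less than $k$, with
$$\|(g-P_j)\circ\delta_j\|_{W^{k,p}(S_0)}\lesssim2^{-j\kappa}\le2^{-j\gamma}.$$
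Let $c_j$ be the coefficient in $P_j$ of a fixed monomial of degree $l$. Then $|c_0|\lesssim1$, and comparison on $S_j\cap S_{j+1}$ gives $|c_j-c_{j+1}|\lesssim2^{j(l-\gamma)}$.

If $l<\gamma$, let $c=\lim c_j$. If $l>\gamma$, let $c=0$. In both cases $|c_j-c|\lesssim2^{j(l-\gamma)}$. The polynomial $P_g$ with coefficients $c$ therefore satisfies
$$\|(g-P_g)\circ\delta_j\|_{W^{k,p}(S_0)}\lesssim2^{-j\gamma}.$$
These polynomials define $P$ and give the stated bound.

Finally, the coefficients of $\db P=-\db(f-P)$ are polynomials of degree less than $\gamma-1$. Their compositions with $\delta_j$ are $O(2^{-j(\gamma-1)})$ in $L^p(S_0)$. Hence they vanish.
\end{proof}

\subsection{Solving the equation near a vertex}

\begin{pro}\label{cone}
If $f\in W^{k,p}(\Gamma_2)$ is a $\db$-closed $(0,q)$ form, then $\db u=f$ has a solution on $\Gamma_{1/2}$ with $\|u\|_{W^{k,p}(\Gamma_{1/2})}\lesssim\|f\|_{W^{k,p}(\Gamma_2)}$.
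\end{pro}

\begin{proof}
A closed polynomial form has a polynomial primitive. By Lemma \ref{trunc}, we may therefore assume that $[f]_j\le2^{-j\nu}$.

In the coordinates $w=(z'/z_n,z_n)$, the set $\Gamma_2$ is $D\times\{0<|w_n|<2\}$, and $\delta_j$ acts on $w_n$ alone. The Sobolev norms on $S_0$ in the two coordinate systems are equivalent. Let $m$ be the integer for which $s=m-\nu\in(0,1)$. Write
$$F=w_n^{-m}f=F'+d\bar w_n\wedge F'',$$
where $F'$ and $F''$ contain no $d\bar w_n$. Then
\begin{equation}\label{F}
[F']_j\lesssim2^{js},\qquad[F'']_j\lesssim2^{j(1+s)} .
\end{equation}
Since $s<1$, the form $F$ is integrable on $D\times\{|w_n|<2\}$. It is also closed there. Indeed, cutting it off at $|w_n|\approx2^{-j}$ produces an error that involves only $F'$, and this error has $L^1$ norm $O(2^{j(s-1)})$. Writing $\db'$ for $\db$ in the variables $w'$, we thus have $\db'F'=0$ and $\db'F''=\db_nF'$.

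Let $T$ be convolution with $1/(\pi w_n)$ in the variable $w_n$. Take a cutoff $\eta(w_n)$, supported in $|w_n|<2$ and equal to $1$ on $|w_n|\le1$. Put $v=T(\eta F'')$. A dyadic partition of unity in $w_n$ splits $\eta F''$ into pieces $g_i$ supported in $S_i$. By \eqref{F},
$$[Tg_i]_j\lesssim2^{i(1+s)}\,2^{-2i}\,2^{\min(i,j)} .$$
For $|i-j|\le2$, this follows by scaling from the local integrability of the kernel, with all derivatives placed on $g_i$. For $|i-j|>2$, the kernel is smooth on the relevant region, and the $w_n$ derivatives are placed on it. Summing over $i$ and using $0<s<1$ gives $[v]_j\lesssim2^{js}$.

Next, $\db'v=T(\eta\db_nF')=\eta F'-T(\eta_{\bar w_n}F')$. On $|w_n|<1$ we therefore have
$$F-\db v=T(\eta_{\bar w_n}F')=\sum_{l\ge0}w_n^lh_l(w'),\qquad h_l=-\frac1\pi\int\frac{\eta_{\bar\zeta}(\zeta)}{\zeta^{l+1}}F'(\cdot,\zeta)\,dV_\zeta .$$
The forms $h_l$ are closed on $D$ and uniformly bounded in $W^{k,p}(D)$. They vanish if $q=n$. By Theorem \ref{Lip}, they have primitives $u_l$ that are uniformly bounded in $W^{k,p}(D)$. Then
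$$u=w_n^m\Big(v+\sum_{l\ge0}w_n^lu_l\Big)$$
solves $\db u=f$ on $\Gamma_{1/2}$. For $j\ge2$ it satisfies $[u]_j\lesssim2^{-j(m-s)}=2^{-j\nu}$. Now apply \eqref{back}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
At each vertex $x_i$, dilate the coordinates so that $\overline{\Gamma_2}$ lies in the neighborhood where $\Omega$ agrees with $\Gamma$. Let $u_i$ be the local solution from Proposition \ref{cone}. Let $\chi_i$ be a cutoff with small support that equals $1$ near $x_i$. The form
$$f-\sum\db(\chi_iu_i)=\Big(1-\sum\chi_i\Big)f-\sum\db\chi_i\wedge u_i$$
is closed, and its $W^{k,p}$ norm is $\lesssim\|f\|_{W^{k,p}}$. So we may assume that $f$ vanishes on a fixed neighborhood of the vertices.

Let $\pi:X\to\C^n$ be the blow-up at the vertices, with exceptional divisor $E$. At $x_i$, the coordinates $w=(z'/z_n,z_n)$ form a chart of $X$ in which $E=\{w_n=0\}$. Let $\widetilde\Omega$ be the union of $\pi^{-1}(\Omega)$ with the sets $D_i\times\{0\}$ in these charts, where $D_i$ is the base of the cone at $x_i$. Near $E$ it is the product of $D_i$ with a disc. Hence $\widetilde\Omega\Subset X$ is Lipschitz and locally pseudoconvex.

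Consider
$$\lambda=\sum_i(\chi_i\circ\pi)|w'|^2+M|\pi|^2,$$
with the $i$-th term written in the $i$-th chart. This function is smooth near the closure of $\widetilde\Omega$. It is strictly plurisubharmonic near $\overline{D_i}\times\{0\}$ for every $M\ge1$, because $d\pi(\partial/\partial w_n)\ne0$. On the rest of the closure $\pi$ is a local biholomorphism, so $\lambda$ is strictly plurisubharmonic there once $M$ is large.

Fix a positive integer $N\ge\nu+2$. Let $L=\mathcal O(-NE)$ be the line bundle whose holomorphic sections are the functions vanishing to order $N$ along $E$. Since $\pi^*f$ vanishes on a fixed neighborhood of $E$, it is a closed $L$-valued form of comparable $W^{k,p}$ norm. Theorem \ref{Lip} gives a primitive, which we regard as a form $u$ on $\Omega$.

Away from the vertices, $u$ satisfies the required estimate. In each chart, $u=w_n^N\tilde u$ with $\|\tilde u\|_{W^{k,p}(D_i\times\triangle)}\lesssim\|f\|_{W^{k,p}(\Omega)}$. Scaling gives
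$$[u]_j\lesssim2^{-j(N-2/p)}\|f\|_{W^{k,p}(\Omega)}\le2^{-j\nu}\|f\|_{W^{k,p}(\Omega)},\qquad j\ge2,$$
and \eqref{back} completes the proof.
\end{proof}

\begin{remark}\label{H}
In this section, the assumption $p\le2$ was used only to solve $\db$ on the bases $D_i$ and on $\widetilde\Omega$. For $\Omega=\mathbb H$ these are the disc and the bidisc, and $L$ is trivial. There $W^{k,p}$ estimates hold for all $k\ge1$ and $1<p<\infty$ \cite{PZ}. The conclusion of Theorem \ref{main} therefore holds on $\mathbb H$ in that whole range.
\end{remark}

Our last example is biholomorphic to $\triangle^2\times\mathbb H$ and is Lipschitz away from the complex plane $\{w=0\}$. It shows why the vertices are assumed to be isolated.

\begin{example}\label{ex2}
On the bounded pseudoconvex domain
$$\Omega=\{(z,w)\in\C^2\times\mathbb H:\ |z_2|<1,\ |z_1w_2+z_2w_1|<|w_2|/4\}$$
there is a $\db$-closed $(0,1)$ form, smooth near $\overline\Omega$, that has no primitive in $W^{k,p}(\Omega)$ whenever $1<p<\infty$ and $kp\ge4$.
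\end{example}

\begin{proof}
The projection of $\Omega$ to the variables $z$ is $G=\{|z_2|<1,\ |z_1|<|z_2|+\frac14\}$. Each fiber is a truncated complex cone over a convex planar set, so it is connected. Put $b=z_1-\frac12$, $r^2=|b|^2+|z_2|^2$ and
$$f=r^{-4}(\bar b\,d\bar z_2-\bar z_2\,d\bar z_1).$$
This form is closed, and it is smooth near $\overline\Omega$ since $(\frac12,0)\notin\overline G$.

Suppose that $u\in W^{k,p}(\Omega)$ and $\db u=f$. Then $u$ is smooth in $\Omega$ and holomorphic in $w$. After averaging over the rotations $w\mapsto e^{i\theta}w$, we may assume that $u$ is homogeneous of degree $0$ in $w$. Its $w$ derivatives of order $k$ are then homogeneous of degree $-k$. As $kp\ge4$, they lie in $L^p$ only if they vanish. Thus $u$ is constant on each fiber and solves $\db u=f$ on $G$.

Since $\db(\bar b/r^2)=-z_2f$, the function $z_2u+\bar b/r^2$ is holomorphic on $G$. By Hartogs' theorem it extends to the unit bidisc. But it equals $1/(z_1-\frac12)$ on $G\cap\{z_2=0\}$, which is a contradiction.
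\end{proof}

\end{document}
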